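\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\comps}{{\mathbb C}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\cstar}{{C^\ast}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\sep}{{\mathfrak S}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title{A discontinuous homomorphism from a simple $\cstar$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the continuum hypothesis, we construct a discontinuous homomorphism
from a separable, simple, nuclear $\cstar$-algebra, which disproves a
conjecture of E.\ Albrecht and H.\ G.\ Dales. We also determine exactly which
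separable $\cstar$-algebras admit a discontinuous homomorphism.
\end{abstract}

By a {\it homomorphism from\/} a Banach algebra $B$ we mean a linear,
multiplicative map from $B$ into some Banach algebra. Ideals are two-sided, and
need not be closed. The {\it Volterra algebra\/} $R$ is $L^1[0,1]$ with the
product
\[
  (f \ast g)(t) := \int_0^t f(t-s)g(s)\,ds \qquad (t \in [0,1]).
\]
It is commutative and radical. We write $R^\#$ for its unitization, and (CH)
for the continuum hypothesis.

H.\ G.\ Dales and J.\ Esterle showed independently that, under (CH), there is a
discontinuous homomorphism from every infinite-dimensional, commutative
$\cstar$-algebra. By work of R.\ Solovay and W.\ H.\ Woodin, this cannot be
proved in ZFC alone. We shall use the following embedding theorem
(\cite{Est}; see also \cite[Section 5.7]{Dal}):

\begin{theorem}[Esterle] \label{esterle}
Assume {\rm (CH)}. Every commutative, complex algebra of cardinality
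$2^{\aleph_0}$ which has neither an identity nor zero divisors is isomorphic to
a subalgebra of $R$.
\end{theorem}

In the opposite direction, A.\ M.\ Sinclair proved that all homomorphisms from a
{\it unital\/} $\cstar$-algebra without finite-dimensional irreducible
representations are continuous (\cite{Sin}). For general $\cstar$-algebras,
there is the following result from \cite{AD}:

\begin{theorem}[Albrecht--Dales] \label{ad}
Assume {\rm (CH)}. If, for some $n \in \posints$, a $\cstar$-algebra has
infinitely many inequivalent irreducible representations of dimension $n$, then
there is a discontinuous homomorphism from it.
\end{theorem}

Albrecht and Dales conjectured that the answer to the next question is ``yes'':

\begin{question} \label{conj}
Does the converse of Theorem \ref{ad} hold?
\end{question}

Their conjecture has been confirmed for several classes, among them the
$AW^\ast$-algebras (\cite{AD}) and the AF-algebras (\cite{Erm}). We shall see
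that it is false, even for separable, simple, nuclear algebras (Corollary
\ref{counter}). We shall also see how to repair it: for separable algebras, the
condition of Theorem \ref{ad} becomes necessary and sufficient when it is
imposed on the {\it ultrapower\/} (Theorem \ref{main}). The analogue of the
conjecture for group algebras fails as well (Corollary \ref{groups}).

Our construction has a parallel in V.\ Runde's note \cite{Ru2}. There, a radical algebra is
obtained by dividing an amenable Banach algebra by a proper ideal with empty
hull, and such an ideal is detected by using a rank one projection to cut down
to a commutative algebra. A proper ideal with empty hull in a $\cstar$-algebra
is dense, and this suits us, since a homomorphism with such a kernel is
discontinuous. (For other recent work on dense ideals, see \cite{LM}.) No single
projection will do in our case. Instead, each finite set of elements will be
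cut down by a rank one projection of its own, and the resulting characters will
be assembled in an ultrapower.

Fix a free ultrafilter $\U$ on $\posints$. The {\it ultrapower\/} $B_\U$ of a
Banach algebra $B$ is the algebra of bounded sequences in $B$ modulo those which
tend to zero along $\U$. Let
\[
  s_{2n}(Y_1,\dots,Y_{2n}) := \sum_{\sigma} \operatorname{sgn}(\sigma)\,
  Y_{\sigma(1)} \cdots Y_{\sigma(2n)}
\]
be the standard polynomial, and let $J_n(B)$ be the closed ideal generated by its
values on $B$. By the Amitsur--Levitzki theorem, $s_{2n}$ vanishes on the
$n \times n$ matrices over any commutative ring. It is well known that an
irreducible representation of a $\cstar$-algebra $A$ annihilates $J_n(A)$ if and
only if its dimension is at most $n$.

For an ultrafilter $\mathcal W$ on a set $\Omega$, let $V_{\mathcal W}$ be the
quotient of $\ell^\infty(\Omega)$ by the ideal of those functions which vanish
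identically on some member of $\mathcal W$. This is an integral domain, and
$\lim_{\mathcal W}$ is a character on it.

\begin{lemma} \label{norm}
Assume {\rm (CH)}. Let $B$ be a separable Banach algebra, and let
$\psi \colon B \to M_n(V_{\mathcal W})$ be linear and multiplicative. Then there
is a homomorphism $\theta \colon B \to M_n(R^\#)$ with $\ker\theta = \ker\psi$.
\end{lemma}

\begin{proof}
The entries of the matrices in $\psi(B)$ generate a unital subalgebra $V$ of
$V_{\mathcal W}$ of cardinality $2^{\aleph_0}$. The kernel of
$\lim_{\mathcal W}$ in $V$ contains no non-zero idempotent, so it is either zero
or covered by Theorem \ref{esterle}. Hence $V$ embeds into $R^\#$.
\end{proof}

Here is our source of discontinuous homomorphisms:

\begin{proposition} \label{source}
Assume {\rm (CH)}. Let $B$ be a separable Banach algebra, let $J := J_n(B)$, and
suppose that there is a bounded homomorphism $\rho \colon B_\U \to M_n$ with
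$\rho(J_\U) \neq \{0\}$. Then there is a discontinuous homomorphism
$\theta \colon B \to M_n(R^\#)$.
\end{proposition}

\begin{proof}
A {\it system\/} $\Sigma$ consists of unknowns $X_0,\dots,X_r$, integers
$N_0,\dots,N_r \geq 0$, and finitely many equations of the forms
\[
  X_i + X_j = X_k, \qquad X_iX_j = X_k, \qquad \lambda_l X_i = X_j,
\]
where $\lambda = (\lambda_1,\dots,\lambda_s)$ is a list of parameters. There are
countably many systems. For $\lambda \in \comps^s$, a solution of
$\Sigma(\lambda)$ in $B$ or in $B_\U$ is required to satisfy
$\|X_i\| \leq N_i$, and a solution in $M_n$ is required to satisfy
$\|X_i\| \leq \|\rho\| N_i$. Let
\[
  \Lambda_\Sigma := \{ \lambda \in \comps^s : \mbox{every solution of
  $\Sigma(\lambda)$ in $M_n$ has $X_0 = 0$} \}.
\]
By the Tarski--Seidenberg theorem, $\Lambda_\Sigma$ is a real semialgebraic set.
It is therefore a finite union of locally closed sets, and hence
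$\sigma$-compact.

For compact $K \subset \Lambda_\Sigma$, let $E(\Sigma,K)$ be the set of those
$a \in J$ which occur as $X_0$ in a solution of $\Sigma(\lambda)$ in $B$ for some
$\lambda \in K$. We claim that $E(\Sigma,K)$ is nowhere dense in $J$. Suppose
that it is dense in an open ball of $J$. Then each element $\mathbf a$ of the
open ball of $J_\U$ with the same centre and radius is represented by a sequence
in $E(\Sigma,K)$. Choose a solution and a parameter for each term of that
sequence. The parameters converge along $\U$ to some $\lambda \in K$, and the
solutions define a solution of $\Sigma(\lambda)$ in $B_\U$ with
$X_0 = \mathbf a$. Its image under $\rho$ is a solution in $M_n$, so that
$\rho(\mathbf a) = 0$. Thus $\rho$ vanishes on a ball of $J_\U$, contrary to the
hypothesis.

By Baire's theorem, there is $a \in J$ which does not occur as $X_0$ in a
solution of $\Sigma(\lambda)$ in $B$ for any $\Sigma$ and any
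$\lambda \in \Lambda_\Sigma$. Let $\Omega$ be the family of finite subsets of $B$
containing $a$. For $F \in \Omega$, form the system which has one unknown for
each $x \in F$, with bound $\lceil \|x\| \rceil$ and with $X_0$ corresponding to
$a$, and which lists all relations $x+y=z$, $xy=z$, and $\lambda x = y$
($x \neq 0$) that hold in $F$. Its parameter lies outside $\Lambda_\Sigma$. Hence
there is a map $\mu_F \colon F \to M_n$ which preserves these relations and
satisfies
\[
  \mu_F(a) \neq 0 \qquad\mbox{and}\qquad
  \|\mu_F(x)\| \leq \|\rho\| \lceil \|x\| \rceil \quad (x \in F).
\]
Put $\mu_F(x) := 0$ for $x \notin F$, and let $\mathcal W$ be an ultrafilter on
$\Omega$ containing all the sets $\{F : F \supset F_0\}$ with $F_0 \in \Omega$.
Then $\psi(x) := (\mu_F(x))_F$ defines a linear, multiplicative map
$\psi \colon B \to M_n(V_{\mathcal W})$ with $\psi(a) \neq 0$. Its kernel
contains all values of $s_{2n}$, but not $J$, and so is not closed. Now apply
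Lemma \ref{norm}.
\end{proof}

For $\cstar$-algebras, the existence of such a $\rho$ comes down to a lack of
uniformity. Fix $n$, and for $m \in \posints$ consider the polynomial
\[
  q_m := m \sum_{\alpha=1}^m X_\alpha \,
  s_{2n}(Y_{\alpha,1},\dots,Y_{\alpha,2n}) \, Z_\alpha .
\]
For a $\cstar$-algebra $J$, let $S_m(J)$ be the set of values of $q_m$ at
contractions in $J$. These sets increase with $m$, they satisfy
$S_m(J) + S_{m'}(J) \subset S_{m+m'}(J)$, and their union is dense in $J_n(J)$.

\begin{definition}
A $\cstar$-algebra $J$ has {\it property\/} $(U_n)$ if there is $m \in \posints$
such that every contraction in $J$ has distance less than $1/4$ from $S_m(J)$.
\end{definition}

\begin{lemma} \label{dich}
Let $J$ be a $\cstar$-algebra which has no irreducible representation of
dimension at most $n$, and which lacks property $(U_n)$. Then $J_\U$ has
infinitely many inequivalent irreducible representations of dimension at most
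$n$.
\end{lemma}

\begin{proof}
Otherwise $J_\U/J_n(J_\U)$ is finite-dimensional. Let it be spanned by the
classes of the sequences $(x_k^1)_k,\dots,(x_k^d)_k$. Since $J_n(J) = J$,
compactness gives, for each $k$, an $m_k$ such that all the elements
$\sum_i \lambda_i x_k^i$ with $\max_i |\lambda_i| \leq k$ lie within $1/8$ of
$S_{m_k}(J)$. Choose a contraction $x_k$ whose distance from $S_{m_k+k}(J)$ is at
least $1/4$. For any $m$ and any $\lambda_1,\dots,\lambda_d$, the distance of
$x_k - \sum_i \lambda_i x_k^i$ from $S_m(J)$ is at least $1/8$ for all large $k$.
Each element of $S_m(J_\U)$ is represented by a sequence in $S_m(J)$. Hence the
class of $(x_k)_k$ is not in the span, which is absurd.
\end{proof}

To answer Question \ref{conj}, we should therefore look for a simple
$\cstar$-algebra without property $(U_1)$. The closest earlier work is that of
L.\ Robert and M.\ R{\o}rdam (\cite{RR}), who used J.\ Villadsen's Euler class
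technique (\cite{Vil}) to find a sequence of simple, unital, infinite-dimensional
$\cstar$-algebras whose product has a character. For the bearing of these
algebras on commutator ideals, see \cite{GT}. The following construction is a
variant of theirs.

Let $r_1 := 1$ and $r_{k+1} := 2r_k+1$. Let $X_1$ be a point, and let
\[
  X_{k+1} := X_k \times \comps P^{2kr_k} \times \comps P^{2kr_k}.
\]
Denote by $\xi_k$ and $\eta_k$ the tautological line bundles over the two new
factors. We use the same symbol for a bundle and for its pull-backs along
coordinate projections. Choose points $z_k \in X_k$ such that, for each $j$, the
projections to $X_j$ of the $z_k$ with $k \geq j$ are dense. Define Hermitian
vector bundles $E_k$ of rank $r_k$ over $X_k$ by $E_1 := \comps$ and
\[
  E_{k+1} := E_k \oplus (E_k(z_k) \otimes \eta_k) \oplus \xi_k ,
\]
where $E_k(z_k)$ is the fibre at $z_k$. Let $A_k$ be the $\cstar$-algebra of
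endomorphisms of $E_k$, and embed $A_k$ into $A_{k+1}$ through
\[
  a \mapsto a \oplus (a(z_k) \otimes 1) \oplus 0 .
\]
Let $A_\infty$ be the inductive limit.

\begin{proposition} \label{example}
The $\cstar$-algebra $A_\infty$ is separable, nuclear, simple, and
infinite-dimensional, and it lacks property $(U_1)$.
\end{proposition}

\begin{proof}
Only simplicity and the last assertion need proof. A non-zero, closed ideal of
$A_\infty$ contains a non-zero element $a$ of some $A_j$. By the choice of the
points, there is $k \geq j$ such that the image of $a$ in $A_k$ does not vanish
at $z_k$. For $l > k$, the image of $a$ in $A_l$ then vanishes nowhere, and thus
generates $A_l$ as a closed ideal. So $A_\infty$ is simple.

Let $k < l$, and write $E_l = \xi_k \oplus F$. The bundle $F$ is a sum of line
bundles $\zeta$. Of these, $2r_k$ come from
$E_k \oplus (E_k(z_k) \otimes \eta_k)$, and for each $j$ with $k<j<l$ there are
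one copy of $\xi_j$ and $r_j$ copies of $\eta_j$. Put $\alpha_j := c_1(\xi_j)$
and $\beta_j := c_1(\eta_j)$. The monomials in the $\alpha_j$ and $\beta_j$
($j<l$) in which $\alpha_j$ and $\beta_j$ have exponents at most $2jr_j$ form a
basis of $H^\ast(X_l;\mathbb Z)$. The Euler class of
$\operatorname{Hom}(\xi_k,F)^{\oplus k}$ is
$\prod_\zeta (c_1(\zeta) - \alpha_k)^k$. In this product, the basis element
\[
  \alpha_k^{2kr_k} \prod_{k<j<l} \alpha_j^{k} \beta_j^{kr_j}
\]
arises in exactly one way: one has to take $c_1(\zeta)$ from every factor that
belongs to some $j>k$, and $-\alpha_k$ from all the others. So the Euler class is
non-zero, and any $k$ sections of $\operatorname{Hom}(\xi_k,F)$ have a common
zero.

An element of $A_l$ gives such a section by restriction to $\xi_k$ and projection
onto $F$. Consequently, for any $a_1,\dots,a_k \in A_l$ there is $\omega \in X_l$
such that the line $\xi_k(\omega)$ is invariant under
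$a_1(\omega),\dots,a_k(\omega)$. In other words, cutting down by the rank one
projection onto this line is a character on the algebra generated by
$a_1,\dots,a_k$.

Now let $m \in \posints$, let $k := 3m$, and let $p \in A_{k+1}$ be the
projection onto $\xi_k$. Consider
\[
  c = m\sum_{\alpha=1}^m x_\alpha (y_\alpha y_\alpha' - y_\alpha' y_\alpha)
  w_\alpha
\]
with all entries in $A_l$, where $l>k$. Choose $\omega$ as above for the $3m$
elements $y_\alpha, y_\alpha', w_\alpha$. On $\xi_k(\omega)$, the operator
$c(\omega)$ is zero, whereas $p(\omega)$ is the identity. Thus $\|p-c\| \geq 1$.
Since $\bigcup_l A_l$ is dense, $p$ has distance at least $1$ from
$S_m(A_\infty)$.
\end{proof}

Next, we show that the ultrapower accounts for {\it all\/} discontinuous
homomorphisms. This takes two lemmas, neither of which uses (CH).

For a $\cstar$-algebra $A$, we write $M(A)$ for its multiplier algebra,
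$|x|^2 := x^\ast x$, and $\her(b) := \overline{bAb}$ for $b \in A_+$. We need
two facts from \cite[Propositions 1.4.5 and 1.4.10]{Ped}:
\begin{itemize}
\item[(F)] If $x^\ast x \leq a$, then $x = ua^{1/4}$ for some $u \in A$.
\item[(R)] If $z^\ast z \leq \sum_{i=1}^r x_i^\ast x_i$, then
$zz^\ast = \sum_{i=1}^r z_i^\ast z_i$ for some $z_i \in A$ with
$z_iz_i^\ast \leq x_ix_i^\ast$.
\end{itemize}
Call a non-empty set $P \subset A_+$ a {\it Dixmier cone\/} if it is closed under
addition and if $x^\ast x \leq p \in P$ implies $xx^\ast \in P$. Such a set is a
hereditary cone, and it contains $w^\ast pw$ for all $p \in P$ and $w \in A$. For
$c \in A_+$, (R) shows that
\[
  P[c] := \Big\{ \sum_{i=1}^r x_i^\ast x_i + p \,:\,
  r \in \posints, \ x_ix_i^\ast \leq c, \ p \in P \Big\}
\]
is a Dixmier cone containing $P$ and $c$. These cones and their roots are studied
in \cite{GKT}.

Let $\theta$ be a discontinuous homomorphism from $A$. Its separating space
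$\sep$ is the set of all limits $\lim_k \theta(x_k)$ with $x_k \to 0$. It is a
closed subspace with $\theta(A)\sep \subset \sep$. Let $\nu(a)$ be the operator
of left multiplication by $\theta(a)$ on $\sep$, and put
\[
  I := \ker\nu, \qquad L := \overline{I}, \qquad
  \mathcal I := \{ y \in M(L) : LyL \subset I \}.
\]
We use two standard results (\cite[Section 5.2]{Dal}). First, the map
$x \mapsto \theta(ax)$ is continuous for each $a \in I$. Second, there is the
{\it stability lemma\/}: for every sequence $(a_k)$ in $A$, the spaces
$\overline{\theta(a_1 \cdots a_k)\sep}$ coincide for all large $k$. The
arguments for (i) to (iv) below go back to Sinclair and Esterle.

\begin{lemma} \label{ideal}
In this situation, the following hold.
\begin{enumerate}
\item If $a \in A_+$ and $a^t \in I$ for one $t>0$, then $a^t \in I$ for all
$t>0$.
\item If $x^\ast x \leq a \in I$, then $x \in I$. In particular,
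$I_+ := I \cap A_+$ is a Dixmier cone.
\item There is no infinite sequence of pairwise orthogonal elements in
$A_+ \setminus I$.
\item The algebras $A/L$ and $M(L)/\overline{\mathcal I}$ are
finite-dimensional, and $I \neq L$.
\item If $b \in A$, $v \in L$, and $b - v^\ast bv \in I$, then $b \in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $t_0 := \inf\{t>0 : a^t \in I\}$ is positive, and let
$0<t_1<t_2<\cdots$ converge to $t_0$. By the stability lemma, there is $k$ with
$\overline{\theta(a^{t_k})\sep} = \overline{\theta(a^{t_{k+1}})\sep}$. Choose
$u>0$ with $t_k+u < t_0 < t_{k+1}+u$. Then $\theta(a^u)$ annihilates this space,
so that $a^{t_k+u} \in I$. This contradicts the definition of $t_0$.

(ii) follows from (i) and (F).

(iii) Let $(h_k)$ be pairwise orthogonal, positive contractions, and put
$a_k := \sum_{j \geq k} 2^{-j}h_j$. Then $h_ka_1 \cdots a_{k+1} = 0$. For large
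$k$, the stability lemma thus gives
$2^{-k^2}h_k^{k+1} = h_ka_1 \cdots a_k \in I$, and so $h_k \in I$.

(iv) An infinite-dimensional $\cstar$-algebra has a self-adjoint element with
infinite spectrum. Lifting such an element and applying the functional calculus,
we see that the complement of a closed ideal of infinite codimension always
contains an infinite sequence of pairwise orthogonal, positive elements. By
(iii), $A/L$ is finite-dimensional. Suppose that $(y_k)$ is such a sequence in
$M(L) \setminus \overline{\mathcal I}$. There are $a_k \in L$ with
$y_ka_k \notin I$. By (ii), the orthogonal elements $y_ka_ka_k^\ast y_k$ lie
outside $I$, which contradicts (iii).

By Cohen's factorization theorem, a null sequence in $L$ has the form $(ax_k)$
with $a \in L$ and $x_k \to 0$. So if $I = L$, then $\theta$ is continuous on
$L$, and hence on $A$.

(v) For $x \in L$ and $y \in I$, the spectral radius of $\nu(x) = \nu(x-y)$ is at
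most $\|x-y\|$. So $\nu(L)$ consists of quasinilpotent operators, and
$\nu(b) = \nu(v^\ast)^k\nu(b)\nu(v)^k \to 0$.
\end{proof}

Part (v) only deals with a single term $v^\ast bv$, but we shall meet sums of
such terms. To reduce to one term, we cut down to a hereditary subalgebra which
behaves like a corner of rank one.

\begin{lemma} \label{corner}
Let $h \in L$ be a positive contraction. Suppose that every Dixmier cone in $L$
which contains $I_+$ and some power $h^N$, $N \in \posints$, also contains $h^2$.
Then $h \in I$.
\end{lemma}

\begin{proof}
Assume that $h \notin I$, so that $I_+$ contains no power of $h$. By Zorn's
lemma, there is a Dixmier cone $P \supset I_+$ in $L$ which is maximal among
those containing no power of $h$. By maximality and the hypothesis,
\begin{equation} \label{max}
  h^2 \in P[c] \qquad (c \in L_+ \setminus P).
\end{equation}

The set $P' := \{ c \in L_+ : c^2 \in P \}$ is again a Dixmier cone. It is closed
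under addition because $(c+d)^2 \leq 2c^2+2d^2$. If $0 \leq c \leq d \in P'$,
then $d^{1/2}cd^{1/2} \leq d^2$, so that $c^2 \leq c^{1/2}dc^{1/2} \in P$.
Finally, $(x^\ast x)^2 = z^\ast z$ and $(xx^\ast)^2 = zz^\ast$ for $z := x|x|$.
Since $P'$ contains $P$ but no power of $h$, we have $P' = P$.

We claim that there is $b_0 \in L_+ \setminus P$ such that
\begin{equation} \label{min}
  c,d \in \her(b_0)_+, \quad cd = 0, \quad c \notin P
  \qquad\Longrightarrow\qquad d \in I.
\end{equation}
If not, then starting from $c_0 := h$ we find orthogonal elements
$c_{k+1}, d_{k+1} \in \her(c_k)_+$ with $c_{k+1} \notin P$ and
$d_{k+1} \notin I$. The $d_k$ are pairwise orthogonal, contrary to Lemma
\ref{ideal}(iii).

By (\ref{max}), we have $h^2 = \sum_i x_i^\ast x_i + p$ with
$x_ix_i^\ast \leq b_0$ and $p \in P$. Since $h^4 \notin P$, there is $i$ with
$hx_i^\ast x_ih \notin P$. Put $b := x_ih^2x_i^\ast$. Then $b \leq b_0$ and
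$b \notin P$, and hence $b^2 \notin P$. By (\ref{max}) again, $P[b^2]$ contains
$h^2$, and therefore $b$. Write
\[
  b = \sum_{j=1}^r y_j^\ast y_j + p' \qquad\mbox{with}\qquad
  y_jy_j^\ast \leq b^2, \quad p' \in P.
\]
The self-adjoint elements $a_j := 2r\,y_j^\ast y_j - b$ lie in $\her(b_0)$, and
\[
  rb = \sum_j a_j + 2rp' \leq \sum_j (a_j)_+ + 2rp'.
\]
So $(a_j)_+ \notin P$ for some $j$, and (\ref{min}) yields $(a_j)_- \in I$. Apply
(R) to the inequality $b \leq 2r\,y_j^\ast y_j + (a_j)_-$. We obtain $z \in L$
with $b - z^\ast z \in I$ and $zz^\ast \leq 2rb^2$. By (F), $z = b^{1/2}v$ for
some $v \in L$. Thus $b - v^\ast bv \in I$, and Lemma \ref{ideal}(v) gives
$b \in I_+ \subset P$, a contradiction.
\end{proof}

We can now prove the corrected form of the conjecture.

\begin{theorem} \label{main}
Assume {\rm (CH)}. For a separable $\cstar$-algebra $A$, the following are
equivalent.
\begin{enumerate}
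\item There is a discontinuous homomorphism from $A$.
\item For some $n \in \posints$, the ultrapower $A_\U$ has infinitely many
inequivalent irreducible representations of dimension $n$.
\item For some $n \in \posints$, there is a discontinuous homomorphism
$A \to M_n(R^\#)$.
\end{enumerate}
The implication {\rm (i)} $\Rightarrow$ {\rm (ii)} holds without {\rm (CH)}.
\end{theorem}

\begin{proof}
(iii) $\Rightarrow$ (i) is trivial.

(ii) $\Rightarrow$ (iii). Let $J := J_n(A)$. If $A/J$ is finite-dimensional,
then so is $A_\U/J_\U \cong A/J$. One of the given representations therefore does
not annihilate $J_\U$, and Proposition \ref{source} applies.

Otherwise we are in the case treated by Albrecht and Dales: for some $d \leq n$,
there are inequivalent irreducible representations $\pi_k \colon A \to M_d$
($k \in \posints$). Passing to a subsequence, we may suppose that they converge
pointwise to a $^\ast$-homomorphism $\pi$. Only finitely many $\pi_k$ annihilate
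$\ker\pi$. If $a$ is strictly positive in $\ker\pi$, then $\pi_k(a) \to 0$, but
$\pi_k(a) \neq 0$ for large $k$. The map $A \to M_d(V_\U)$ given by $(\pi_k)_k$
thus annihilates $(a-\varepsilon)_+$ for each $\varepsilon>0$, but not $a$. Its
kernel is not closed, and Lemma \ref{norm} applies.

(i) $\Rightarrow$ (ii). Let $\theta$ be a discontinuous homomorphism from $A$,
and let $I$, $L$, and $\mathcal I$ be as above. By Lemma \ref{ideal}(iv), there
is $n$ such that $s_{2n}$ vanishes on $A/L$ and on $M(L)/\overline{\mathcal I}$.
In particular, $J := J_n(A) \subset L$.

Assume that (ii) fails. The finite-dimensional irreducible representations of $A$
and of $J_\U$ extend to $A_\U$. Hence $A/J$ is finite-dimensional, and by Lemma
\ref{dich}, $J$ has property $(U_n)$. Let $q = q_m$ be the polynomial which this
property provides.

Since $I \neq L$, there is a positive element in $L \setminus I$. Adding a
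strictly positive element of $L$ and rescaling, we obtain a strictly positive
contraction $h \in L$ with $h \notin I$. We shall reach a contradiction by showing
that $h$ satisfies the hypothesis of Lemma \ref{corner}.

We first cut $h$ into pieces. Choose $t_0 \in (0,1/2]$ such that the spectrum of
$h+J$ misses $(0,t_0)$. We shall choose positive numbers $t_1,t_2,\dots$ with
\[
  t_{k+1} \leq t_k^{k+2} \qquad (k \geq 0).
\]
Let $e_k := \varphi_k(h)$, where $\varphi_k$ is $0$ on $[0,t_{k+1}]$, is $1$ on
$[t_k,1]$, and is affine in between. For $k \geq 3$, put
\[
  f_k := (e_k - e_{k-1})^{1/2}, \qquad d_k := e_{k+1} - e_{k-2}, \qquad
  g_k := e_{k+3} - e_{k-3}.
\]
Then $d_k$ is a contraction in $J$, we have $d_kf_k = g_kf_k = f_k$ and
$\|f_kh\| \leq t_{k-1}$, and $g_kg_l = 0$ whenever $|k-l| \geq 7$.

The numbers $t_1,\dots,t_5$ are subject to no further condition. Let $k \geq 3$,
and suppose that $t_0,\dots,t_{k+2}$, and thus $d_k$, have been fixed. There is a
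tuple $x_k = (x_{k,i})_i$ of contractions in $J$ with
\begin{equation} \label{approx}
  \| q(x_k) - d_k \| < 1/3 .
\end{equation}
Since $h$ is strictly positive, (\ref{approx}) persists if each $x_{k,i}$ is
replaced by $\varphi(h)x_{k,i}\varphi(h)$ for a suitable continuous
$\varphi \colon [0,1] \to [0,1]$ which vanishes near $0$. We do this, and then
take $t_{k+3}$ so small that $e_{k+3}x_{k,i} = x_{k,i} = x_{k,i}e_{k+3}$ for all
$i$. This completes the choice.

Put
\[
  \tilde x_{k,i} := g_kx_{k,i}g_k = (1-e_{k-3})\,x_{k,i}\,(1-e_{k-3}).
\]
Removing the factors $1-e_{k-3}$ from $q(\tilde x_k)$ one at a time, we see that
\[
  q(x_k) - q(\tilde x_k) = \sum_{\tau=1}^T u_{k,\tau}\,e_{k-3}\,v_{k,\tau},
\]
where the $u_{k,\tau}$ and $v_{k,\tau}$ are contractions in $M(L)$ and $T$ depends
only on $q$. Let $z_{k,\tau} := e_{k-3}v_{k,\tau}f_kh$. From (\ref{approx}) and
$d_kf_k = f_k$, we obtain
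\begin{equation} \label{local}
  \frac49 |f_kh|^2 \leq |q(x_k)f_kh|^2 \leq
  2|q(\tilde x_k)f_kh|^2 + 2T \sum_{\tau=1}^T |z_{k,\tau}|^2 .
\end{equation}

Let $S$ be the set of all $k \geq 3$ in one residue class modulo $7$. The algebras
$\her(g_k)$ with $k \in S$ are pairwise orthogonal, and each member of the
approximate identity $(e_l)$ annihilates all but finitely many of them. So the
series $X_i := \sum_{k \in S} \tilde x_{k,i}$ converge strictly in $M(L)$. The
series
\[
  w_S := \sum_{k \in S} f_kh \qquad\mbox{and}\qquad
  D_\tau := \sum_{k \in S} |z_{k,\tau}|^2
\]
converge in norm, and by orthogonality,
\[
  w_S^2 = \sum_{k \in S} |f_kh|^2 \qquad\mbox{and}\qquad
  |q(X)w_S|^2 = \sum_{k \in S} |q(\tilde x_k)f_kh|^2 .
\]
By the choice of $n$, we have $q(X) \in \overline{\mathcal I}$. Take
$y \in \mathcal I$ with $\|q(X)-y\| \leq 1/6$. Then $|yw_S|^2 \in I_+$ and
$|q(X)w_S|^2 \leq 2|yw_S|^2 + w_S^2/18$. Summing (\ref{local}) over $S$ therefore
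gives
\begin{equation} \label{global}
  \frac13 w_S^2 \leq 4|yw_S|^2 + 2T\sum_{\tau=1}^T D_\tau .
\end{equation}

Now let $P$ be a Dixmier cone in $L$ which contains $I_+$ and $h^N$. Fix $\tau$,
write $z_k$ for $z_{k,\tau}$, and put
\[
  z := \sum_{k \in S} z_k \qquad\mbox{and}\qquad
  u := \sum_{j,k \in S,\; j<k} z_j^\ast z_k .
\]
The element $z_k$ begins with the factor $e_{k-3}$, and $z_j^\ast z_k$ begins with
$f_j$. For $j<k$ in $S$, both factors are functions of $h$ which vanish on
$[0,t_{k-2}]$. Hence $z_k$ and $z_j^\ast z_k$ each have the form $h^Nc$ with
$c \in L$ and
\[
  \|c\| \leq t_{k-2}^{-N}\,t_{k-1} \leq t_{k-2}^{k-N}.
\]
Since $\sum_k k\,t_{k-2}^{k-N} < \infty$, there are $z',u' \in L$ with
$z = h^Nz'$ and $u = h^Nu'$. Using $(1+u')^\ast h^N(1+u') \geq 0$, we conclude
that
\[
  D_\tau = z^\ast z - u - u^\ast \leq
  z'^\ast h^{2N}z' + h^N + u'^\ast h^Nu' \in P .
\]
By (\ref{global}), $w_S^2 \in P$ for each of the seven classes $S$. Moreover,
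$he_2h \leq t_3^{-N}h^N$. Consequently,
\[
  h^2 = he_2h + \sum_S w_S^2 \in P .
\]
Lemma \ref{corner} now yields $h \in I$, which is the desired contradiction.
\end{proof}

The answer to Question \ref{conj} follows:

\begin{corollary} \label{counter}
Assume {\rm (CH)}. There is a discontinuous homomorphism from the separable,
simple, nuclear $\cstar$-algebra $A_\infty$ into the Volterra algebra, although
$A_\infty$ has no finite-dimensional irreducible representation.
\end{corollary}

\begin{proof}
By Proposition \ref{example} and Lemma \ref{dich}, the ultrapower of
$A_\infty = J_1(A_\infty)$ has a character. Proposition \ref{source} gives a
discontinuous homomorphism into $R^\#$. Its range lies in $R$ because $A_\infty$
has no character.
\end{proof}

Let $\mathcal K$ denote the compact operators on $\ell^2$. The ultrapower of
$A_\infty \otimes \mathcal K$ has two isometries with orthogonal ranges among its
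multipliers, and hence no finite-dimensional irreducible representation. By
Theorem \ref{main}, all homomorphisms from $A_\infty \otimes \mathcal K$ are
continuous. Under (CH), this property is thus lost on passing to the full corner
$A_\infty$.

The condition of Albrecht and Dales has also been studied for group algebras (see
\cite{Ru1}). Proposition \ref{source} shows that it is not necessary there
either.

\begin{corollary} \label{groups}
Assume {\rm (CH)}. Let $G$ be a countable group whose commutator subgroup contains
elements of arbitrarily large commutator length. Then there is a discontinuous
homomorphism $\ell^1(G) \to R^\#$. Among these groups is an amenable one whose
finite-dimensional representations are all trivial.
\end{corollary}

\begin{proof}
Let $\Gamma := G^{\posints}/\U$. The map $\delta_{[g_k]} \mapsto (\delta_{g_k})_k$
embeds $\ell^1(\Gamma)$ isometrically as a subalgebra of $\ell^1(G)_\U$. The
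sequences $(f_k)$ with $\lim_\U \|f_k\|_\infty = 0$ form a closed ideal $N$ of
$\ell^1(G)_\U$. For an arbitrary element $(f_k)$, the function
$[g_k] \mapsto \lim_\U f_k(g_k)$ lies in $\ell^1(\Gamma)$. It differs from $(f_k)$
by an element of $N$, as one sees by evaluating each term of the difference at a
point of largest modulus. So $\ell^1(G)_\U = \ell^1(\Gamma) \oplus N$, and every
character of $\Gamma$ extends to a character of $\ell^1(G)_\U$.

Choose $g_k \in [G,G]$ of commutator length at least $k$. Then
$[g_k] \notin [\Gamma,\Gamma]$, so some character of $\Gamma$ is different from
$1$ at $[g_k]$. Its extension does not vanish at
$(\delta_e - \delta_{g_k})_k \in J_1(\ell^1(G))_\U$, and Proposition \ref{source}
applies with $n=1$.

For the example, let $\mathbb F$ be the algebraic closure of $\mathbb F_3$. Let
$U$ and $Z$ be the spaces of linear and of quadratic forms in
$\mathbb F[t_1,t_2,\dots]$. Equip $H := U \times U \times Z$ with the product
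\[
  (u,v,z)(u',v',z') := (u+u',\,v+v',\,z+z'+uv'-vu').
\]
Let $SL_2(\mathbb F)$ act on the pairs $(u,v)$ in the natural way, and put
$G := H \rtimes SL_2(\mathbb F)$. This group is countable and locally finite,
hence amenable. The subgroup $Z$ is central and equals $[H,H]$.

A product of $m$ commutators in $G$ involves only $4m$ linear forms. If it lies in
$Z$, it is therefore a quadratic form of rank at most $4m$. So the commutator
length of $t_1^2 + \cdots + t_{4m+1}^2$ exceeds $m$.

The group $SL_2(\mathbb F)$ is a perfect torsion group without proper subgroups of
finite index. By the Jordan--Schur theorem, its finite-dimensional complex
representations are trivial. Its normal closure in $G$ maps onto $G/Z$, as one sees
by taking commutators with $-1$. It therefore contains $[G,G] \supset Z$, and so
equals $G$. Hence all finite-dimensional representations of $G$ are trivial.
\end{proof}

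Proposition \ref{source} holds for all separable Banach algebras, whereas our proof
of the converse depends on positivity. We do not know the answer to the following:

\begin{question}
Let $G$ be a countable group such that there is a discontinuous homomorphism from
$\ell^1(G)$. Must $\ell^1(G)_\U$ have infinitely many inequivalent irreducible
representations of some fixed finite dimension?
\end{question}

\end{document}
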